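# Orbit convexity and Stein complexifications for non-compact groups

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $X=G/K$ be a Riemannian symmetric space of the non-compact type, with complexification $X_{\mathbb C}=G_{\mathbb C}/K_{\mathbb C}$ and base point $x_o$. In the usual notation, put $\Omega=\{Y\in\mathfrak a:|\alpha(Y)|<\frac\pi2\ \text{for all roots }\alpha\}$, and let $\Xi=G\exp(i\Omega).x_o$ be the complex crown. Using asymptotics of spherical functions, Krötz [19] proved that for $Y\in\Omega$

$$G\exp(iY).x_o\cap K_{\mathbb C}A_{\mathbb C}.x_o\subseteq K_{\mathbb C}A\exp(i\operatorname{conv}(\mathcal WY)).x_o. \tag{1}$$

Since $K_{\mathbb C}\backslash X_{\mathbb C}=G_{\mathbb C}\backslash(X_{\mathbb C}\times X_{\mathbb C})$, this is a statement about the way complex orbits meet the $G$-invariant domain $\Xi\times\Xi$. In this form it belongs to a general problem. Suppose that a real group $G$ acts on a complex manifold $D$. Does $D$ lie in a manifold on which $G_{\mathbb C}$ acts? Do the complex orbits meet $D$ in convex sets? Is $G_{\mathbb C}D$ Stein?

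There are two classical cases in which all answers are positive. The first is *Heinzner's complexification theorem* [11], where $G$ is compact and $D$ is Stein. The second concerns the Lorentz group acting on a power of the future tube. There the *Bargmann–Hall–Wightman theorem* [10] describes the orbits. The Stein property is the *extended future tube conjecture*, proved by Zhou [27] in dimension four (see also [12]) and by Heinzner and Schützdeller [16] in all dimensions. Kukol [21] recently treated unipotent subgroups of the Lorentz group.

For other non-compact groups the results are partial. Complexified actions exist for abelian and certain nilpotent groups on taut Stein manifolds [18]; see also [13]. The criteria of [12, 28] for the Stein property assume that an ambient $G_{\mathbb C}$-space is given and that $D$ is orbit connected in it. Some hypothesis is needed: $\mathrm{Sl}(2,\mathbb R)$ acts properly on the disc, and the complexification of this action is $\mathbb P^1$.

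We show that the equivariant form of Grauert's definition of a Stein manifold suffices. Call $D$ **$G$-Stein** if $G$ acts properly and $D$ has a smooth invariant strictly plurisubharmonic function whose sublevel sets are compact modulo $G$. For compact $G$ this means that $D$ is Stein. For semisimple $G$ it means that $\Gamma\backslash D$ is Stein for a torsion-free cocompact lattice $\Gamma$. The admissible groups are specified in Subsection 1.1. They include all connected linear semisimple, connected compact and simply connected solvable groups. Our main result is the following (cf. Theorem 2.1).

**Theorem 1.** *Every $G$-Stein manifold $D$ is an open subset of a Stein $G_{\mathbb C}$-manifold $D_{\mathbb C}=G_{\mathbb C}D$, to which all equivariant holomorphic maps extend. If $z$ and $gz$ lie in $D$, then $g=h\exp(i\xi)$ with $h\in G$ and $\xi\in\mathfrak g$, where*

$$\exp(it\xi)z\in D\quad(0\le t\le1),\qquad |\operatorname{Re}\operatorname{spec}(\operatorname{ad}\xi)|<\pi .$$

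*The invariant holomorphic functions on $D$ define a normal Stein quotient.*

Thus the ambient space and orbit connectedness are conclusions, and are no longer hypotheses. The crown shows that the constant $\pi$ cannot be lowered. The Lorentzian theorems above follow in a few lines (Section 4). For symmetric spaces we obtain the following (cf. Theorem 3.1 and Corollary 3.2).

**Theorem 2.** *For every $X$ and every $n$, the extended crown $G_{\mathbb C}\Xi^n\subseteq X_{\mathbb C}^n$ is Stein and saturated for the categorical quotient. Every $G$-invariant holomorphic function on $\Xi^n$ extends to it and is a holomorphic function of the polynomial invariants.*

The theorem holds also for products of smaller crowns. For $n=2$ we compute the extended domain, and this gives a geometric proof of (1).

Here is the idea of the proof of Theorem 1. Invariant plurisubharmonic functions are convex along the curves $\exp(it\xi)z$. For compact $G$ these curves are geodesics of a Cartan–Hadamard manifold. In general they are geodesics of $G\backslash G_{\mathbb C}$, which may have conjugate points and need not be geodesically connected. Two estimates overcome this. One bounds the speed of a geodesic inside a sublevel set. The other keeps geodesics away from conjugate points, by a continuity argument for holomorphic strips. It may be viewed as a finite-length version of Loeb's spectral obstruction [22].

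We then construct $D_{\mathbb C}$ as a leaf space, following Palais [25]. The Stein property comes from slices and the minimum principle. That part adapts methods of [12, 14, 23]. Local quotients for proper actions were constructed by Heinzner and Stratmann [17].

For compact groups, $D$ is also Runge in $D_{\mathbb C}$, and singularities are allowed [11]. We do not address these two points.

## 1. Basic facts on real forms and $G$-Stein manifolds

This section fixes the class of groups, introduces polar coordinates in $G_{\mathbb C}$, and collects what we need about invariant exhaustions and quotients.

### 1.1. Notation

Let $G_{\mathbb C}$ be a closed connected complex subgroup of $\mathrm{Gl}(N,\mathbb C)$ with an antiholomorphic involution $\sigma$. Let $G$ be the identity component of the fixed group, and $\mathfrak g$ its Lie algebra. We assume that $G_{\mathbb C}/G$ is simply connected. This says that $G_{\mathbb C}$ is the universal complexification of $G$.

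For $\xi\in\mathfrak g$ let $\operatorname{sp}(\xi)$ be the maximum of $|\operatorname{Im}\lambda|$ over the eigenvalues $\lambda$ of $\xi$ on $\mathbb C^N$. This function is continuous, homogeneous and $\operatorname{Ad}(G)$-invariant. It is positive on the non-zero elements of the Lie algebra of any compact subgroup.

### 1.2. Polar coordinates

Set
$$\Lambda=\{\xi\in\mathfrak g:\ |\operatorname{Re}\lambda|<\pi\ \text{for all eigenvalues }\lambda\text{ of }\operatorname{ad}\xi\}.$$

**Lemma 1.2.1.** *The map $G\times\Lambda\to G_{\mathbb C}$, $(h,\xi)\mapsto h\exp(i\xi)$, is an open embedding.*

*Proof.* Modulo $\mathfrak g$, the right-trivialized differential of $\xi\mapsto\exp(i\xi)$ is $i\sin(\operatorname{ad}\xi)/\operatorname{ad}\xi$. It is invertible for $\xi\in\Lambda$, so the map is a local diffeomorphism.

The preimage of $G$ in the universal cover of $G_{\mathbb C}$ is connected. To prove injectivity we may therefore assume that $G_{\mathbb C}$ is simply connected. For $g=h\exp(i\xi)$ we have

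$$\sigma(g)^{-1}g=\exp(2i\xi). \tag{1.2.1}$$

So suppose that $\exp(2i\xi)=\exp(2i\xi')$ with $\xi,\xi'\in\Lambda$. The operators $e^{2i\operatorname{ad}\xi}-1$ and $\operatorname{ad}\xi$ have the same kernel. Hence $[\xi,\xi']=0$ and $\exp(2i(\xi-\xi'))=1$.

Pass to the quotient by the radical, which is simply connected and semisimple. There the nilpotent parts of $\xi$ and $\xi'$ agree. The semisimple parts lie in a common Cartan subalgebra and differ by an element of $\pi Q^\vee$, where $Q^\vee$ is the coroot lattice. Their real parts $H,H'$ satisfy $|\alpha|<\pi$ for all roots $\alpha$.

Suitable Weyl conjugates of $H$ and $H'$ lie in the closed fundamental alcove, and hence coincide. This point lies on no affine wall, so its stabilizer in the affine Weyl group consists of linear maps. Thus $H=H'$, and $\xi-\xi'$ lies in the radical. The radical is simply connected and solvable, so it contains no circle. Therefore $\xi=\xi'$. ∎

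### 1.3. $G$-Stein manifolds

Let $G$ act properly and by biholomorphisms on a connected complex manifold $D$. A *$G$-exhaustion* is a smooth invariant strictly plurisubharmonic function $u$ such that each set $D^c=\{u\le c\}$ is compact modulo $G$. So $D$ is $G$-Stein if it has a $G$-exhaustion.

Fix such a function $u$. Put $d^cu=-du\circ J$ and $\beta=dd^cu$. Then $|v|^2=\beta(v,Jv)$ is an invariant Kähler metric. For $\xi\in\mathfrak g$ let $\xi_D$ be the induced vector field. The moment map is

$$\mu^\xi=du(J\xi_D),\qquad d\mu^\xi=\beta(\xi_D,\cdot).$$

We write $D_0=\mu^{-1}(0)$.

Denote the local flow of $J\xi_D$ by $e^{it\xi}z$. The point $e^{(s+it)\xi}z:=\exp(s\xi)e^{it\xi}z$ depends holomorphically on $(s+it,z)$, and

$$h\,e^{i\xi}z=e^{i\operatorname{Ad}(h)\xi}hz\qquad(h\in G). \tag{1.3.1}$$

If $\gamma(t)=e^{it\xi}z$ is defined on $[0,1]$, we call $\gamma$ a *segment with generator $\xi$*. Along a segment,

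$$(u\circ\gamma)'=\mu^\xi(\gamma),\qquad (u\circ\gamma)''=|\xi_D(\gamma)|^2. \tag{1.3.2}$$

In particular, a segment with endpoints in $D^c$ lies in $D^c$.

By properness there is a smooth family of Euclidean norms $\|\cdot\|_z$ on $\mathfrak g$ with $\|\operatorname{Ad}(h)\xi\|_{hz}=\|\xi\|_z$. For each $c$ there is a constant $C$ such that, for $z\in D^c$ and $\xi\ne0$,

$$|\xi_D(z)|\le C\|\xi\|_z,\qquad \big|d_z\|\xi\|_z\big|\le C\|\xi\|_z,\qquad \|\xi\|_z\le C\big(\operatorname{sp}(\xi)+|\xi_D(z)|\big). \tag{1.3.3}$$

All three inequalities follow from homogeneity and compactness modulo $G$. For the last one, note that stabilizers are compact, so $\operatorname{sp}(\xi)$ and $\xi_D(z)$ cannot both vanish.

**Proposition 1.3.1.** *Suppose that $G$ has a torsion-free cocompact lattice $\Gamma$, as it does when it is semisimple. A proper $G$-manifold $D$ is $G$-Stein if and only if $\Gamma\backslash D$ is Stein. Connected invariant Stein open subsets of a $G$-Stein manifold are then $G$-Stein.*

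*Proof.* A $G$-exhaustion descends to a strictly plurisubharmonic exhaustion of $\Gamma\backslash D$. Conversely, if $\rho$ is such an exhaustion, then $z\mapsto\int_{\Gamma\backslash G}\rho(\Gamma gz)\,dg$ is a $G$-exhaustion. The last assertion holds because locally Stein open subsets of a Stein manifold are Stein [5]. ∎

### 1.4. Quotients

We shall use three known results.

**(Q1)** [23, 26] Let $V$ be a module for a complex reductive group $H$. The space $V/\!/H$ is normal. It carries the quotient topology and the sheaf of invariant holomorphic functions. Closed invariant sets have closed images, and two points have the same image exactly when their orbit closures meet. Outside a nowhere dense analytic subset of $V/\!/H$, the slice representation $(H',V')$ of the closed orbit satisfies $V'/\!/H'=(V')^{H'}$. The quotient of a Stein manifold by a free proper action of $H$ is Stein.

**(Q2)** [15] Let a complex reductive group $H$ act holomorphically on a complex space $Z$. Let $P:Z\to Q$ be an invariant holomorphic map with $\mathcal O_Q=(P_*\mathcal O_Z)^H$, such that every point of $Q$ has a neighborhood with Stein preimage. If $Q$ is Stein, then $Z$ is Stein.

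**(Q3)** [7, 9, 24] A continuous function on a normal space is plurisubharmonic if it is so outside a nowhere dense analytic set. A complex space is Stein if it has a continuous exhaustion $\psi$ with the following property: for every smooth compactly supported real $f$, the function $\psi+tf$ is plurisubharmonic for small $|t|$.

## 2. The complexification theorem

The precise form of the main result is as follows.

**Theorem 2.1.** *Let $D$ be $G$-Stein. There is a complex manifold $D_{\mathbb C}$ with a holomorphic $G_{\mathbb C}$-action which contains $D$ as an open $G$-invariant subset, satisfies $G_{\mathbb C}D=D_{\mathbb C}$, and has the following properties.*

1. *If $z,gz\in D$, then $g=h\exp(i\xi)$ with unique $h\in G$ and $\xi\in\Lambda$, and $\exp(it\xi)z\in D$ for $0\le t\le1$. The sets $D^c$ are closed in $D_{\mathbb C}$.*
2. *Every $G$-equivariant holomorphic map from $D$ to a complex space with a holomorphic $G_{\mathbb C}$-action extends uniquely to an equivariant holomorphic map on $D_{\mathbb C}$.*
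3. *The closure of each orbit $G_{\mathbb C}z$ meets $D_0$ in exactly one $G$-orbit $P(z)$. With the quotient topology of $P$ and the sheaf $(P_*\mathcal O)^{G_{\mathbb C}}$, the set $Q=D_0/G$ is a normal Stein space. In particular $\mathcal O(D)^G=\mathcal O(Q)$.*
4. *$D_{\mathbb C}$ and $D$ are Stein.*

An invariant open subset $D$ of a $G_{\mathbb C}$-manifold is *orbit connected* if $\{g\in G_{\mathbb C}:gz\in D\}$ is connected for each $z\in D$.

**Corollary 2.2.** *Let $D_j\subseteq Z_j$ be orbit connected $G$-Stein open subsets of $G_{\mathbb C}$-manifolds, $1\le j\le n$. Then $D=\prod D_j$ is orbit connected in $\prod Z_j$ for the diagonal action. If $D$ is $G$-Stein, then $G_{\mathbb C}D\simeq D_{\mathbb C}$, and so $G_{\mathbb C}D$ is Stein.*

### 2.1. Estimates for segments

**Lemma 2.1.1.** *Given $c$ and $R$, there is a constant $C'$ such that every segment $\gamma$ in $D^c$ whose generator satisfies $\operatorname{sp}(\xi)\le R$ has $\|\xi\|_{\gamma(t)}\le C'$ for all $t$.*

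*Proof.* Assume $\xi\neq0$. Put $n(t)=\|\xi\|_{\gamma(t)}$ and $F=u\circ\gamma$. By (1.3.2) and (1.3.3) there are positive constants $a,b,C$, depending only on $c$ and $R$, such that

$$|(1/n)'|\le C,\qquad F''\ge an^2-b.$$

Fix $t_0$. By symmetry we may take $t_0\le\frac12$. With $\varepsilon=1/n(t_0)$ we have $n(t_0+r)\ge(\varepsilon+Cr)^{-1}$. Hence

$$2(c-\min u)\ge F(0)+F(1)-2F(\tfrac12)=\int_0^1\min(t,1-t)F''(t)\,dt\ge a\int_0^{1/4}\frac{r\,dr}{(\varepsilon+Cr)^2}-\frac b4 .$$

The right side tends to infinity as $\varepsilon\to0$. So $\varepsilon$ is bounded below. ∎

**Lemma 2.1.2.** *Let $z_k\to z$ in $D$ and $\xi_k\to\xi$ in $\mathfrak g$. If the points $e^{i\xi_k}z_k$ are defined and $u$ is bounded on them, then $e^{i\xi}z$ is defined.*

*Proof.* The segments $e^{it\xi_k}z_k$ lie in a fixed set $D^c$. By Lemma 2.1.1 and (1.3.3) their speed is uniformly bounded. The same then holds for $e^{it\xi}z$ on its interval of definition in $[0,1]$. Since $D^c$ is compact modulo isometries, it is complete. So this integral curve extends to $[0,1]$. ∎

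The next estimate is the main step.

**Proposition 2.1.3.** *The generator of every segment lies in $\Lambda$.*

*Proof.* Suppose that this fails for $\gamma(t)=e^{it\xi}z$. After reversing and shortening $\gamma$, we may assume that $\operatorname{ad}\xi$ has an eigenvalue $\pi+ib$. Choose an eigenvector $E\in\mathfrak g_{\mathbb C}$ with $\eta=\operatorname{Re}E\ne0$. The elements

$$\eta_s=e^{\pi s}\operatorname{Ad}(\exp(-s\xi))\eta=\operatorname{Re}(e^{-ibs}E)\qquad(s\in\mathbb R)$$

form a compact subset of $\mathfrak g$. Thus conjugates of $\eta$ tend to $0$, and $\operatorname{sp}(\eta)=0$. By (1.3.3), the field $\eta_D$ has no zeros.

Choose $c$ with $\gamma\subseteq D^c$. Let $I$ be the set of $r\in\mathbb R$ for which

$$w_r(s,t)=e^{ir\sin(\pi t)\eta_s}\gamma(t)$$

is defined for all $s\in\mathbb R$ and $t\in[0,1]$. Then $0\in I$, and $I$ is open by compactness. For $r\in I$ consider

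$$F_r(\zeta)=e^{(re^{\pi\zeta})\eta}\,e^{\zeta\xi}z,\qquad 0\le\operatorname{Im}\zeta\le1 .$$

By (1.3.1), this holomorphic map is defined on the whole strip, and $F_r(s+it)\in G\,w_r(s,t)$. Hence $u\circ F_r$ is a bounded subharmonic function. On the two boundary lines $\sin(\pi t)=0$, so $u\circ F_r\le c$ there. The Phragmén–Lindelöf principle gives

$$u(w_r(s,t))\le c\qquad(r\in I).$$

By Lemma 2.1.2, $I$ is closed. Therefore $I=\mathbb R$.

Now take $s=0$ and $t=\frac12$. The convex function $r\mapsto u(e^{ir\eta}\gamma(\frac12))$ is bounded on $\mathbb R$, and hence constant. By (1.3.2), $\eta_D$ vanishes at $\gamma(\frac12)$. This is a contradiction. ∎

### 2.2. Construction of $D_{\mathbb C}$

Let $\mathcal D\subseteq G_{\mathbb C}\times D$ be the set of pairs $(h\exp(i\xi),z)$ with $h\in G$ and $e^{i\xi}z$ defined. For such a pair put

$$h\exp(i\xi)\cdot z=h\,e^{i\xi}z .$$

By Lemma 1.2.1 and Proposition 2.1.3, $\mathcal D$ is open and this is a well defined smooth map $\mathcal D\to D$.

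**Lemma 2.2.1.** *If $(g_k,z_k)\in\mathcal D$ converges to $(g,z)\in G_{\mathbb C}\times D$ and $u(g_k\cdot z_k)$ is bounded, then $(g,z)\in\mathcal D$.*

*Proof.* Write $g_k=h_k\exp(i\xi_k)$. By (1.2.1), $\exp(2i\xi_k)$ converges in $\mathrm{Gl}(N,\mathbb C)$. So $\operatorname{sp}(\xi_k)$ is bounded. By Lemma 2.1.1, $\xi_k$ is bounded. Along a subsequence $\xi_k\to\xi$, and then $h_k\to h\in G$. Now apply Lemma 2.1.2. ∎

**Lemma 2.2.2.** *The map $(g,z)\mapsto g\cdot z$ is holomorphic. If $(g',z)\in\mathcal D$, then $(g,g'\cdot z)\in\mathcal D$ if and only if $(gg',z)\in\mathcal D$. In that case $g\cdot(g'\cdot z)=(gg')\cdot z$.*

*Proof.* Extend $\eta\mapsto\eta_D$ to $\mathfrak g_{\mathbb C}$ by $(i\eta)_D=J\eta_D$. Let $\eta^R$ be the right invariant field on $G_{\mathbb C}$. The fields $(\eta^R,\eta_D)$ define a holomorphic foliation of $G_{\mathbb C}\times D$. Its leaves project locally biholomorphically to $G_{\mathbb C}$.

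For fixed $z$, the graph $\{(g,g\cdot z):(g,z)\in\mathcal D\}$ lies in the leaf through $(1,z)$, because its points are reached along these fields. It is open in the leaf, being a section over an open subset of $G_{\mathbb C}$. It is closed in the leaf by Lemma 2.2.1. So the graph is the whole leaf.

It follows that $g\cdot z$ is holomorphic in $g$. It is holomorphic in $z$ because the flows involved are holomorphic. Right translations of $G_{\mathbb C}$ permute the leaves. Thus the leaf through $(g',g'\cdot z)$ is both the graph for $z$ and the right translate by $g'$ of the graph for $g'\cdot z$. This is the remaining assertion. ∎

By Lemma 2.2.2,

$$(g,z)\sim(gg'^{-1},g'\cdot z)\qquad((g',z)\in\mathcal D)$$

is an equivalence relation on $G_{\mathbb C}\times D$. Let $D_{\mathbb C}$ be the quotient. The quotient map is open, and the relation is closed by Lemma 2.2.1. So $D_{\mathbb C}$ is Hausdorff and second countable.

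The injections $z\mapsto[g,z]$ form a holomorphic atlas, and $G_{\mathbb C}$ acts holomorphically from the left. Identify $z$ with $[1,z]$. For $z\in D$ we then have

$$gz\in D\iff(g,z)\in\mathcal D .$$

This proves the first part of assertion 1. If points $z_k\in D^c$ converge to $gz$ with $z\in D$, then Lemma 2.2.1, applied to $(g,g^{-1}z_k)$, gives $gz\in D$. So $D^c$ is closed in $D_{\mathbb C}$.

Let $f$ be as in assertion 2. The identity $f(e^{\zeta\xi}z)=\exp(\zeta\xi)f(z)$ holds for real $\zeta$, and hence on the strip where it is defined. So $[g,z]\mapsto gf(z)$ is the required extension.

### 2.3. Slices

Fix $m\in D_0$. Let $L$ be its stabilizer in $G$, a compact group with Lie algebra $\mathfrak l$.

Suppose that $h\exp(i\xi)$ fixes $m$, with $\xi$ as in assertion 1. Then $u$ is convex along $e^{it\xi}m$, has derivative $0$ at $t=0$, and has equal values at both ends. So $\xi_D(m)=0$. Hence the stabilizer of $m$ in $G_{\mathbb C}$ is the reductive group $L_{\mathbb C}=L\exp(i\mathfrak l)$, and

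$$T_mD=\mathfrak g.m\oplus J(\mathfrak g.m)\oplus V,$$

where $V$ is the orthogonal complement of $\mathfrak g_{\mathbb C}.m$.

Linearizing the $L$-action at $m$ gives an $L$-equivariant holomorphic embedding $\iota$ of a ball $V_r\subseteq V$ into $D$. It satisfies $\iota(0)=m$, and $d\iota_0$ is the inclusion. Put $\mathcal N=G_{\mathbb C}\times_{L_{\mathbb C}}V$ and

$$\Theta[g,v]=g\,\iota(v)\qquad(v\in V_r).$$

This is a well defined equivariant holomorphic map from an open subset of $\mathcal N$ to $D_{\mathbb C}$. Indeed, $|\exp(it\xi)v|^2$ is convex in $t$ for $\xi\in\mathfrak l$. The identity theorem therefore gives $\iota(lv)=l\iota(v)$ whenever $l\in L_{\mathbb C}$ and $v,lv\in V_r$.

Choose an $L$-invariant complement $\mathfrak l^\perp$ of $\mathfrak l$ in $\mathfrak g$, and an $L$-invariant norm on $W=\mathfrak l^\perp\oplus V$ extending that of $V$. By the slice theorem for proper actions, the map

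$$G\times_LW\to D,\qquad[h,(\eta,v)]\mapsto z=h\exp(i\eta)\iota(v),$$

is an open embedding on $\{|w|<\varepsilon_0\}$ for small $\varepsilon_0$, where $w=(\eta,v)$. Let $U_\varepsilon$ be the image of $\{|w|<\varepsilon\}$. The lift $z\mapsto\tilde z=[h\exp(i\eta),v]$ is a $G$-equivariant holomorphic inverse of $\Theta$ on $U_{\varepsilon_0}$.

**Lemma 2.3.1.** *For every small $\varepsilon>0$ there are $\delta>0$ and $\varepsilon'\in(0,\varepsilon)$ such that $u<u(m)+\delta$ on $U_{\varepsilon'}$ and the following holds. If $z\in U_{\varepsilon'}$, $gz\in D$ and $u(gz)<u(m)+2\delta$, then $gz\in U_\varepsilon$ and $\widetilde{gz}=g\tilde z$.*

*Proof.* Write

$$u(\iota(v))=u(m)+\operatorname{Re}p(v)+\tfrac14|v|^2+O(|v|^3),$$

with an $L$-invariant holomorphic polynomial $p$ of degree at most $2$ and $p(0)=0$. The function $[g,v]\mapsto\operatorname{Re}p(v)$ on $\mathcal N$ is pluriharmonic and $G_{\mathbb C}$-invariant. It pulls back to a function $q$ on $U_{\varepsilon_0}$ which is constant along segments in $U_{\varepsilon_0}$.

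The function $u-q$ is critical along $Gm$. Its Hessian $\mathcal H$ at $m$ therefore has $\mathfrak g.m$ in its kernel. It also satisfies $\mathcal H(x,y)+\mathcal H(Jx,Jy)=\langle x,y\rangle$. Hence $\mathcal H(Jx,y)=\langle Jx,y\rangle$ for $x\in\mathfrak g.m$. Since $\mathcal H$ is positive definite on $V$, it is positive definite on $J(\mathfrak g.m)\oplus V$. So, for some $a>0$ and all small $w$,

$$u-q\ge u(m)+a|w|^2 .$$

Take $\delta=a\varepsilon^2/3$. Choose $\varepsilon'$ such that $|q|<\delta$ and $u<u(m)+\delta$ on $U_{\varepsilon'}$. Write $g=h\exp(i\xi)$ as in assertion 1. By convexity, $u<u(m)+2\delta$ along the segment $e^{it\xi}z$. At a first point of this segment on $\partial U_\varepsilon$ we would have

$$u\ge u(m)+a\varepsilon^2+q(z)>u(m)+2\delta .$$

So the segment stays in $U_\varepsilon$, and it lifts to $\exp(it\xi)\tilde z$. ∎

**Lemma 2.3.2.** *The following assertions hold.*

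1. *Distinct $G$-orbits in $D_0$ have disjoint $G_{\mathbb C}$-invariant neighborhoods. The closure of each orbit $G_{\mathbb C}z$ meets $D_0$ in exactly one $G$-orbit $P(z)$.*
2. *The value of $u$ on $P(z)$ is the infimum of $u$ on $G_{\mathbb C}z\cap D$.*
3. *Every invariant neighborhood of $m\in D_0$ contains a $P$-saturated one which $\Theta$ identifies with $\mathcal N_S=G_{\mathbb C}\times_{L_{\mathbb C}}S$. Here $S\subseteq V$ is the preimage of a Stein open subset of $V/\!/L_{\mathbb C}$. On this neighborhood the fibers of $P$ are those of $\mathcal N_S\to S/\!/L_{\mathbb C}$.*

*Proof.* 1. Let $m,m'\in D_0$ lie in distinct $G$-orbits, with $u(m')\le u(m)$. Choose $\varepsilon$ with $m'\notin\overline{U_\varepsilon}$. By Lemma 2.3.1, $G_{\mathbb C}U_{\varepsilon'}$ misses the neighborhood $\{u<u(m)+\delta\}\setminus\overline{U_\varepsilon}$ of $m'$. This gives the separation, and with it the uniqueness of $P(z)$. For existence, note that $u$ attains a minimum on the closed invariant subset $\overline{G_{\mathbb C}z}\cap D$ of $D$. A minimum point lies in $D_0$ by (1.3.2).

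2. Let $m\in P(z)$. The orbit $G_{\mathbb C}z$ meets every $U_{\varepsilon'}$. By Lemma 2.3.1, a point of this orbit with $u<u(m)$ would lie in every $U_\varepsilon$, and hence in $Gm$. This is impossible. The opposite inequality follows by continuity.

3. By Lemma 2.3.1, $\Theta$ maps $G_{\mathbb C}\tilde U_{\varepsilon'}$ biholomorphically onto $G_{\mathbb C}U_{\varepsilon'}$. By (Q1) we can choose $S$ with $0\in S\subseteq L_{\mathbb C}V_{\varepsilon'}$. Then $\mathcal N_S\subseteq G_{\mathbb C}\tilde U_{\varepsilon'}$.

Let $z\in\Theta(\mathcal N_S)$ and $m'\in P(z)$. Moving $z$ in its orbit, we may assume that $z\in U_{\varepsilon'}$. By 2., $u(m')<u(m)+\delta$. If $g_kz\to m'$, then Lemma 2.3.1 shows that $g_kz\in U_\varepsilon$ for large $k$, and that $g_k\tilde z\to\tilde m'$. As $\mathcal N_S$ contains the closures of its orbits, $m'\in\Theta(\mathcal N_S)$.

Any $z'$ with $P(z')=P(z)$ has $m'$ in its orbit closure. It therefore lies in the open invariant set $\Theta(\mathcal N_S)$. Finally, two points of this set have the same image under $P$ exactly when their orbit closures meet inside it. Now use (Q1). ∎

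By Lemma 2.3.2, $Q$ is a normal Hausdorff complex space with charts $S/\!/L_{\mathbb C}$. The fibers of $P$ are the classes of points whose orbit closures meet. So neither $D_{\mathbb C}$ nor the quotient $P$ depends on $u$.

### 2.4. Proof of Theorem 2.1

It remains to prove the Stein properties. Define $\psi$ on $Q$ by

$$\psi(P(z))=\inf\{u(gz):gz\in D\}.$$

As an infimum, $\psi$ is upper semicontinuous. By Lemma 2.3.2(2), its sublevel sets are the compact sets $P(D_0\cap D^c)$. So $\psi$ is a continuous exhaustion.

We claim that $\psi$ is plurisubharmonic. By (Q1) and (Q3), it suffices to check this near points $P(m)$, $m\in D_0$, with $V/\!/L_{\mathbb C}=V^L$. There $Q$ is a neighborhood of $0$ in $V^L$. Over it lies the complex submanifold $M\simeq G_{\mathbb C}/L_{\mathbb C}\times(V^L\cap S)$ of $D_{\mathbb C}$, on which $P$ is the second projection.

For $v=0$, the function $\eta\mapsto u(\exp(i\eta)\iota(v))$ on $\mathfrak l^\perp$ has a non-degenerate critical point at $0$. So for small $v\in V^L$ it has a critical point $\eta(v)$ depending smoothly on $v$. Put $j(v)=\exp(i\eta(v))\iota(v)$. The map $G\times\mathfrak l^\perp\to G_{\mathbb C}/L_{\mathbb C}$, $(h,\eta)\mapsto h\exp(i\eta)L_{\mathbb C}$, is a submersion near $(1,0)$. Hence $du$ vanishes on $\mathfrak g_{\mathbb C}.j(v)$. That is, $j(v)\in D_0$, and so $\psi=u\circ j$.

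For a tangent vector $x$ at $v$ write $dj(x)=a(x)+b(x)$, where $a(x)\in\mathfrak g_{\mathbb C}.j(v)$ and $b(x)\in TM$ is orthogonal to this space. Then $b$ is complex linear. Since $du$ vanishes on $\mathfrak g_{\mathbb C}.j(v)$, we get $d^c\psi=j^*d^cu$.

The identity $\mu\circ j=0$ says that $dj(x)$ is $\beta$-orthogonal to $\mathfrak g.j(v)$. This space is isotropic, because $\mu$ vanishes on $Gj(v)$. It follows that $a(x)\in\mathfrak g.j(v)$. Consequently

$$dd^c\psi(x,Jx)=\beta(dj(x),dj(Jx))=|b(x)|^2\ge0,$$

which proves the claim.

Next let $f$ be smooth and real with compact support in $Q$, and choose $c\ge\psi$ on its support. Let $\chi$ be smooth, with $0\le\chi\le1$, equal to $1$ on $(-\infty,c+1]$ and to $0$ on $[c+2,\infty)$. For small $|t|$, the function $u+t\chi(u)\,f\circ P$ is again a $G$-exhaustion, and its infimum along orbits is $\psi+tf$. By the claim, $\psi+tf$ is plurisubharmonic. Thus $Q$ is Stein by (Q3).

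The group $G_{\mathbb C}$ need not be reductive, so consider

$$Z=\mathrm{Gl}(N,\mathbb C)\times_{G_{\mathbb C}}D_{\mathbb C}\to Q.$$

The preimage of a chart $S/\!/L_{\mathbb C}$ is $\mathrm{Gl}(N,\mathbb C)\times_{L_{\mathbb C}}S$, which is Stein by (Q1). So $Z$ is Stein by (Q2). Since $D_{\mathbb C}$ is a fiber of $Z\to\mathrm{Gl}(N,\mathbb C)/G_{\mathbb C}$, it is Stein as well.

Finally, let $\rho\ge0$ be a strictly plurisubharmonic exhaustion of $D_{\mathbb C}$. The sets $D^c$ are closed in $D_{\mathbb C}$, so $u+\rho$ exhausts $D$. Hence $D$ is Stein. ∎

*Proof of Corollary 2.2.* First let $D\subseteq Z$ be any orbit connected $G$-Stein open subset. For $z\in D$, the graph of $g\mapsto gz$ over the connected set $\{g:gz\in D\}$ lies in the leaf through $(1,z)$. So the local biholomorphism $D_{\mathbb C}\to Z$ extending the inclusion is injective, with image $G_{\mathbb C}D$.

Apply this to each $D_j$. If $z_j,gz_j\in D_j$ for all $j$, then $g=h_j\exp(i\xi_j)$ with $\xi_j\in\Lambda$ and $\exp(it\xi_j)z_j\in D_j$. By Lemma 1.2.1 all the $\xi_j$ are equal. So the product is orbit connected, and the first paragraph applies to it if it is $G$-Stein. ∎

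## 3. Applications: Extended crowns

Now let $G_{\mathbb C}$ be semisimple and simply connected. We use the notation of [19]. Thus $\mathfrak g=\mathfrak k+\mathfrak p$ is a Cartan decomposition with involution $\theta$, and $\mathfrak a\subseteq\mathfrak p$ is maximal abelian. The restricted root spaces are $\mathfrak g^\alpha$, the Weyl group is $\mathcal W$, and $G=NAK$. We write $B$ for the Killing form.

For a non-empty open convex $\mathcal W$-invariant set $\omega\subseteq\Omega$ put $\Xi_\omega=G\exp(i\omega).x_o$. For $\omega\subseteq\mathfrak a$ put $T(\omega)=A\exp(i\omega)$. Let $P_n:X_{\mathbb C}^n\to X_{\mathbb C}^n/\!/G_{\mathbb C}$ be the categorical quotient for the diagonal action.

**Theorem 3.1.** *The domain $D=\Xi_{\omega_1}\times\dots\times\Xi_{\omega_n}$ is $G$-Stein and orbit connected in $X_{\mathbb C}^n$, and*

$$D_{\mathbb C}=G_{\mathbb C}D=P_n^{-1}(P_n(D)).$$

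*This domain and its image $P_n(D)$ are open and Stein, and $\mathcal O(D)^G=\mathcal O(P_n(D))$.*

For two points the image can be computed. Let $P_X:X_{\mathbb C}\to X_{\mathbb C}/\!/K_{\mathbb C}$ be the quotient map, so that $P_2(g_1x_o,g_2x_o)=P_X(g_2^{-1}g_1x_o)$.

**Corollary 3.2.** *One has $P_2(\Xi_{\omega_1}\times\Xi_{\omega_2})=P_X\big(T(\omega_1-\omega_2).x_o\big)$.*

We use two facts about the crown. The map $G\times_K\operatorname{Ad}(K)\Omega\to\Xi$, $[g,Y]\mapsto g\exp(iY).x_o$, is a diffeomorphism onto an open subset of $X_{\mathbb C}$ [1]. Moreover $\Xi\subseteq N_{\mathbb C}A_{\mathbb C}.x_o$ [8], and the same holds for the opposite group $\overline N$.

### 3.1. An exhaustion

Let $f$ be a smooth $\mathcal W$-invariant exhaustion of $\omega$ with positive definite Hessian. Put $u_f(g\exp(iY).x_o)=f(Y)$. This function is smooth by [4]. The plurisubharmonicity in the next lemma is due to Burns, Halverscheid and Hind [3]. We include the computation because we also need the moment map.

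**Lemma 3.1.1.** *The function $u_f$ is a $G$-exhaustion of $\Xi_\omega$. Identifying $\mathfrak g^*$ with $\mathfrak g$ by $B$, its moment map is $\mu(g\exp(iY).x_o)=\operatorname{Ad}(g)\nabla f(Y)$.*

*Proof.* Write $D=\Xi_\omega$. Let $z=\exp(iY).x_o$ with $Y$ regular, and identify the tangent space at $z$ with $\mathfrak p_{\mathbb C}$. For $E\in\mathfrak g^\alpha$ put $y=\alpha(Y)$ and $F=\frac12(E-\theta E)$. Then $E_D(z)=e^{-iy}F$ and $(\theta E)_D(z)=-e^{iy}F$. So at $z$,

$$JE_D=-\cot(2y)\,E_D-\frac1{\sin 2y}(\theta E)_D .$$

Thus $JE_D$ is tangent to the orbit, and $\mu^E(z)=0$. Elements of $\mathfrak z_{\mathfrak k}(\mathfrak a)$ fix $z$. For $H\in\mathfrak a$ we have $\mu^H(z)=B(\nabla f(Y),H)$. This gives the formula for $\mu$, for singular $Y$ by continuity.

It follows that $\beta(\xi_D,\eta_D)=B(\nabla f(Y),[\xi,\eta])$ at $z$. Let $E$ run through orthogonal bases of the positive root spaces. Then $\mathfrak a_{\mathbb C}$ and the lines $\mathbb CF$ are mutually orthogonal for the Levi form. On $\mathfrak a_{\mathbb C}$ the Levi form is the Hessian of $f$, and

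$$\beta(F,JF)=\frac{\alpha(\nabla f(Y))}{\sin2\alpha(Y)}\,\big(-B(E,\theta E)\big).$$

Since $f$ is invariant under the reflection in $\alpha$, the ratio $\alpha(\nabla f(Y))/\alpha(Y)$ is an average of second derivatives of $f$. So it is positive and locally bounded below. Also $|2\alpha(Y)|<\pi$. The Levi form is therefore positive definite, including at singular $Y$. ∎

For each simple root $\alpha$, choose an irreducible spherical representation $\varrho_\alpha$ of $G_{\mathbb C}$ whose highest restricted weight $\lambda_\alpha$ is a positive multiple of the corresponding fundamental weight. With non-zero $K_{\mathbb C}$-fixed vectors $v$ in it and $v^*$ in its dual, define the invariant polynomial

$$p_\alpha(g_1x_o,g_2x_o)=\langle\varrho_\alpha(g_2^{-1}g_1)v,v^*\rangle .$$

Choose a function $f_j$ as above on each $\omega_j$.

**Lemma 3.1.2.** *The function*

$$u(z_1,\dots,z_n)=\sum_ju_{f_j}(z_j)+\sum_{j\ge2}\sum_\alpha|p_\alpha(z_j,z_1)|^2$$

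*is a $G$-exhaustion of $\prod\Xi_{\omega_j}$. At the point with $z_j=g_j\exp(iY_j).x_o$, its moment map is $\sum_j\operatorname{Ad}(g_j)\nabla f_j(Y_j)$.*

*Proof.* The $p_\alpha$ are $G_{\mathbb C}$-invariant, so they do not contribute to $\mu$. Only the compactness of sublevel sets modulo $G$ needs proof.

By the decomposition $G=K\overline{A^+}K$, it suffices to show the following. Let $z_k\to z$ and $z_k'\to z'$ in $\Xi$, and let $H_k\in\overline{\mathfrak a^+}$ satisfy $\alpha(H_k)\to\infty$ for a simple root $\alpha$. Then $p_\alpha(\exp(H_k)z_k,z'_k)\to\infty$.

Every weight of $\varrho_\alpha$ other than $\lambda_\alpha$ has the form $\lambda_\alpha-\alpha-(\text{a sum of positive roots})$. So $e^{-\lambda_\alpha(H_k)}\varrho_\alpha(\exp H_k)$ tends to the projection $\Pi$ onto the highest weight line. Write $z=\bar na.x_o$ and $z'=n'a'.x_o$. Then

$$e^{-\lambda_\alpha(H_k)}p_\alpha(\exp(H_k)z_k,z_k')\longrightarrow a^{\lambda_\alpha}(a')^{-\lambda_\alpha}\langle\Pi v,v^*\rangle\ne0 .$$

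Since $\lambda_\alpha(H_k)\to\infty$, the assertion follows. ∎

Each $\Xi_\omega$ is orbit connected in $X_{\mathbb C}$, because $\Xi_\omega$ and $K_{\mathbb C}$ are connected. So Corollary 2.2 shows that $(\Xi_\omega)_{\mathbb C}=X_{\mathbb C}$. It also shows that the product $D$ is orbit connected and that $G_{\mathbb C}D=D_{\mathbb C}$ is Stein.

### 3.2. Proof of Theorem 3.1

It remains to prove saturation. For a homomorphism $\tau:\mathbb C^*\to G_{\mathbb C}$, let $R(\tau)$ be the parabolic subgroup of those $p$ for which $\tau(\zeta)p\tau(\zeta)^{-1}$ converges as $\zeta\to0$. Call $\tau$ *real* if it maps the unit circle into $G$.

If $\tau$ is real, then $\sigma R(\tau)$ is opposite to $R(\tau)$, and their intersection is the centralizer of $\tau$. The unipotent radical of $R(\tau)$ acts simply transitively on the Levi subgroups. Hence any $\tau$ has at most one real conjugate under $R(\tau)$.

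The first assertion of the next lemma is a form of the known inclusion of the crown in the cycle spaces of flag domains [6].

**Lemma 3.2.1.** *Let $\tau_0$ be real with values in $K_{\mathbb C}$, and put $R=R(\tau_0)$. If $gx_o\in\Xi_\omega$, then $g=hp$ with $h\in G$ and $p\in R$. Moreover the disc*

$$\Delta_p(\zeta)=\tau_0(\zeta)p\,\tau_0(\zeta)^{-1}x_o\qquad(|\zeta|\le1)$$

*lies in $\Xi_\omega$.*

*Proof.* The set $\{g:gx_o\in\Xi_\omega\}$ is connected. Let $\mathcal E$ be the subset where the conclusion holds. It contains $1$. It is open, because $G\times R\to G_{\mathbb C}$ is a submersion and $\Delta_p(\zeta)$ is jointly continuous. We show that it is closed.

Let $g_k=h_kp_k\in\mathcal E$ converge to $g$, with $gx_o\in\Xi_\omega$. The boundary of $\Delta_{p_k}$ lies in $Gg_kx_o$. By the maximum principle, all these discs lie in one set $\{u_f\le c\}$.

Write $\tau_0(e^{-t})=\exp(it\xi)$ with $\xi\in\mathfrak k$. The curve $t\mapsto h_k\Delta_{p_k}(e^{-t})$ is a segment starting at $g_kx_o$, with generator $\operatorname{Ad}(h_k)\xi$. By Lemma 2.1.1 these generators are bounded. The adjoint orbit of $\xi$ is closed, and its stabilizer in $G$ centralizes $\tau_0$. After moving elements of this stabilizer from $h_k$ to $p_k$ and passing to a subsequence, we get $h_k\to h\in G$ and $p_k\to p\in R$.

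By Theorem 2.1(1), the set $\{u_f\le c\}$ is closed in $X_{\mathbb C}$. So it contains $\Delta_p$, and $g\in\mathcal E$. ∎

Now let $z=(z_1,\dots,z_n)\in D$. By the Hilbert–Mumford theorem [2], there is a $\tau$ such that $z^\infty=\lim_{\zeta\to0}\tau(\zeta)z$ exists and has a closed orbit. Let $R^u$ be the unipotent radical of $R(\tau)$.

Fix $j$. Near $z_j^\infty$, the points attracted to $z_j^\infty$ form a manifold whose tangent space is the sum of the positive weight spaces. This is also the tangent space of the $\tau$-stable orbit $R^uz_j^\infty$, which consists of such points. Hence $z_j\in R^uz_j^\infty$, and an $R^u$-conjugate of $\tau$ fixes $z_j$.

Every circle in $K_{\mathbb C}$ is conjugate into $K$. So this conjugate of $\tau$ has the form $g\tau_0g^{-1}$, with $gx_o=z_j$ and $\tau_0$ as in Lemma 3.2.1. Write $g=hp$. Then $\tau'=h\tau_0h^{-1}$ is a real conjugate of $\tau$ under $R(\tau)$, and

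$$\lim_{\zeta\to0}\tau'(\zeta)z_j=h\Delta_p(0)\in\Xi_{\omega_j}.$$

By uniqueness, $\tau'$ does not depend on $j$. Write $\tau'=r\tau r^{-1}$ with $r\in R^u$. We obtain $rz^\infty=\lim\tau'(\zeta)z\in D$.

Thus the closed orbit in the fiber of $P_n$ through $z$ lies in the open invariant set $G_{\mathbb C}D$. Every orbit in this fiber contains that orbit in its closure, so the whole fiber lies in $G_{\mathbb C}D$. Hence $G_{\mathbb C}D$ is saturated. Its image $P_n(D)$ is then open, and it is the space $Q$ of Theorem 2.1. ∎

### 3.3. Two points, and correlation functions

*Proof of Corollary 3.2.* The inclusion "$\supseteq$" comes from the pairs $(\exp(H+iY_1).x_o,\exp(iY_2).x_o)$ with $H\in\mathfrak a$.

For the converse, note that $P_2$ is constant on orbit closures. By Theorem 2.1(3) we need only consider pairs with $\mu=0$. Modulo $G$, such a pair is $(g\exp(iY_1).x_o,\exp(iY_2).x_o)$ with

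$$\operatorname{Ad}(g)\nabla f_1(Y_1)=-\nabla f_2(Y_2)=:\nu .$$

Elements of $\mathfrak a$ which are $G$-conjugate are $\mathcal W$-conjugate. So we may arrange that $\nabla f_1(Y_1)=\nu$ and $g\in Z_G(\nu)$. We saw that $\alpha(\nabla f_j(Y_j))=0$ if and only if $\alpha(Y_j)=0$. Therefore $Z_G(\nu)$ centralizes $Y_1$ and $Y_2$.

Write $g=k\exp(H)k'$ with $k,k'\in Z_K(\nu)$ and $H\in\mathfrak a$. The pair is then $k\,(\exp(H+iY_1).x_o,\exp(iY_2).x_o)$. Its image under $P_2$ is $P_X(\exp(H+i(Y_1-Y_2)).x_o)$. ∎

Let $\omega_1$ shrink to $\operatorname{conv}(\mathcal WY)$ and $\omega_2$ to $\{0\}$. Since $P_X$ has finite fibers on $A_{\mathbb C}.x_o$, we recover (1).

As an application to harmonic analysis, let $\Gamma\subseteq G$ be a cocompact lattice, and let $\varphi_1,\dots,\varphi_n$ be Maass forms on $\Gamma\backslash X$. They extend holomorphically to $\Xi$ [20]. The correlation function

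$$(z_1,\dots,z_n)\mapsto\int_{\Gamma\backslash G}\varphi_1(gz_1)\cdots\varphi_n(gz_n)\,dg$$

is $G$-invariant on $\Xi^n$. By Theorem 3.1 it extends to $G_{\mathbb C}\Xi^n$ and is a holomorphic function of $P_n(z)$. For $n=2$ and $\varphi_2=\overline{\varphi_1}$, this is the continuation of the spherical function to $P_X^{-1}(P_X(T(2\Omega).x_o))$ used in [19].

## 4. Examples: Tube domains

We end with a class of examples in which a $G$-exhaustion is at hand.

**Proposition 4.1.** *Let $D$ be a complete simply connected Kähler manifold of non-positive sectional curvature, on which $G$ acts properly by holomorphic isometries. Suppose that some orbit $X$ is totally real and totally geodesic. Then $D^n$ is $G$-Stein for all $n$.*

*Proof.* The diagonal orbit in $D^n$ satisfies the same hypotheses, so let $n=1$. The function $u=\operatorname{dist}(\cdot,X)^2$ is smooth and invariant, and its sublevel sets are compact modulo $G$.

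By the second variation formula, $\operatorname{Hess}u(v,v)\ge0$. Equality forces $v$ to be the parallel translate, along the perpendicular to $X$, of a vector tangent to $X$. Since $J$ is parallel and $X$ is totally real, equality cannot hold for both $v$ and $Jv$ unless $v=0$. So $u$ is strictly plurisubharmonic. ∎

This applies to the tube over any irreducible symmetric cone of rank at least two. Here $G$ is the identity component of the group of automorphisms of the cone which preserve the determinant.

### 4.1. The future tube

Let $G=\mathrm{SO}_e(1,d)$ and $G_{\mathbb C}=\mathrm{SO}(d+1,\mathbb C)$ with $d\ge2$, and let $\mathcal T\subseteq\mathbb C^{1+d}$ be the future tube. Each point of $\mathcal T$ is $G$-conjugate to a point $(z_0,z_1,0,\dots,0)$. The numbers $w_\pm=-i(z_0\pm z_1)$ have positive real part, and the Lorentz form takes the value $-w_+w_-\ne0$.

The level sets of $w_+w_-$ in $\{\operatorname{Re}w_\pm>0\}$ are connected. So is the stabilizer $\mathrm{SO}(d,\mathbb C)$. Hence $\mathcal T$ is orbit connected. By Corollary 2.2 and Proposition 4.1, $\mathcal T^n$ is orbit connected and $G_{\mathbb C}\mathcal T^n$ is Stein. These are the theorems of [10, 16, 27].

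### 4.2. Symmetric matrices

Let $G=\mathrm{Sl}(r,\mathbb R)$ act by $Z\mapsto gZg^t$ on

$$\mathcal T=\{Z\in M(r,\mathbb C):Z=Z^t,\ \operatorname{Re}Z>0\}.$$

By Proposition 4.1 and Theorem 2.1, $(\mathcal T^n)_{\mathbb C}$ is Stein for all $r$ and $n$.

For $r\ge3$ it is not a domain in the space of $n$-tuples of symmetric matrices. Indeed, the matrices $e^{\pm i\pi/r}\mathbf 1$ lie in $\mathcal T$ and are congruent under $\mathrm{Sl}(r,\mathbb C)$. But the $G$-invariant holomorphic function $\log\det$ takes the values $\pm i\pi$ on them. So the literal analogue of the Bargmann–Hall–Wightman theorem fails in rank at least three. The abstract complexification of Theorem 2.1, a many-sheeted Stein Riemann domain, takes the place of the extended tube.
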